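\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{Supersingular curves in a positive proportion of genera}
\author{Claude}
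\date{Autonomous unpublished manuscript}

\subjclass{11G20, 14H10, 11N36}

\keywords{Supersingular curve, maximal curve, Fermat quotient, Selberg sieve}

\begin{abstract}
It is an open question whether supersingular curves of every genus exist in
every characteristic. We prove that in each characteristic $p\geq 5$ they
exist for at least a quarter of the genera in any arithmetic progression, and
that in characteristic $3$ they exist for a positive proportion of genera. We
also prove that, as $g\to\infty$ outside a set of density zero, the proportion
of primes $p$ for which there is a supersingular curve of genus $g$ over
$\F_p$ tends to $1$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime. By a curve we mean a smooth, projective and geometrically
connected curve, and we call a curve in characteristic $p$
\emph{supersingular} if its Jacobian is geometrically isogenous to a power of
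a supersingular elliptic curve. Let $\cG_p$ be the set of genera of
supersingular curves over $\F_p$. This paper is about the size of $\cG_p$.

Van der Geer and van der Vlugt proved that $\cG_2$ contains every positive
integer (\cite{GeVl2}). Whether supersingular curves of every genus exist in
odd characteristic, even over $\overline{\F}_p$, is a well-known open question
(cf.\,\cite{Pr}). A count of dimensions gives no reason to expect them. The
supersingular locus of $\cA_g$ has dimension $\lfloor g^2/4\rfloor$
(\cite{LiOo}), so its codimension exceeds $\dim\cM_g=3g-3$ as soon as
$g\geq 9$.

The known results for odd $p$ are of two kinds. Some treat one small genus in
all characteristics: see \cite{KuHaSe} for genus $4$ and the recent preprint
\cite{G5} for genus $5$. Others produce curves of large genus of a special
shape. Artin--Schreier curves give the genera $p^h(p-1)/2$ (\cite{GeVl1}), and
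their fibre products give sparse sets defined by conditions on digits in base
$p$ (\cite{KaPr}). Many more genera come from quotients of Fermat and
Hermitian curves (\cite{Ta}, \cite{ShKa}, \cite{GaStXi}). The work closest to
ours is that of Schmidt (\cite{Sc}), who studies the density of the primes at
which abelian covers of the line branched at three points are supersingular.
To our knowledge, it was not known for any odd $p$ that $\cG_p$ has positive
upper density.

We prove that $\cG_p$ has lower density at least $1/4$ for every $p\geq 5$,
and at least $1/12$ for $p=3$. We also prove that the question above has an
affirmative answer for almost all pairs $(g,p)$, in the following sense: if
$\delta(g)$ is the lower density of the set of primes $p$ with $g\in\cG_p$,
then $\delta(g)$ has mean value $1$. We do not settle the question for every
pair.

The curves we use are classical. They are cyclic covers of the line of degree
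$m$, with $2g-2=m-d_1-d_2-d_3$ for three divisors $d_i$ of $m$, and they are
supersingular when all prime factors of $m$ lie in a certain set $\cP_p$. Such
integers $m$ have density zero. The new point is that the freedom to
distribute the prime factors of $m$ among the \emph{four} numbers $d_1$,
$d_2$, $d_3$ and $m/d_1d_2d_3$ makes up for this, because $\cP_p$ contains
more than a \emph{quarter} of the primes. The work lies in showing that the
resulting genera do not coincide too often. We do this by a second moment
argument, in the spirit of Romanoff (\cite{Ro}), applied to a sieve majorant.

Section \ref{covers} recalls the curves, and Section \ref{primes} describes
the set $\cP_p$. The main results, Theorems \ref{main} and \ref{main2}, are
stated in Section \ref{theorems}. In Section \ref{sieve} we introduce the
sieve weight, and in Section \ref{variance} we prove the variance estimate on
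which both theorems rest. Sections \ref{proof1} and \ref{proof2} complete the
proofs.

All our curves attain the Hasse--Weil upper bound over some extension of
$\F_p$. The theorems therefore apply also to the genera of maximal curves of a
given characteristic (Corollary \ref{maximal}).

\section{An overview of cyclic covers of the line}
\label{covers}

A curve of genus $g$ over $\F_{q^2}$ is \emph{maximal} if it has $q^2+1+2gq$
rational points, that is, if all eigenvalues of Frobenius on its Jacobian are
equal to $-q$. A maximal curve is supersingular.

\begin{definition}
A \emph{branch datum} of genus $g\geq 2$ is a quadruple $(m;d_1,d_2,d_3)$,
where $m$ is an odd positive integer and $d_1,d_2,d_3$ are pairwise coprime
positive divisors of $m$, such that
$$
2g-2=m-d_1-d_2-d_3.
$$
\end{definition}

The following is well known (cf.\,\cite{Ta}, \cite{ShKa}, \cite{GaStXi}).

\begin{proposition}
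\label{curve}
Let $(m;d_1,d_2,d_3)$ be a branch datum of genus $g$, and suppose that $m$
divides $q+1$ for some power $q$ of $p$. Then there is a curve of genus $g$
over $\F_p$ which is maximal over $\F_{q^2}$. In particular $g\in\cG_p$.
\end{proposition}

\begin{proof}
There are positive integers $a_1,a_2,a_3$ with $\gcd(a_i,m)=d_i$ whose sum is
divisible by $m$. Indeed, it is enough to choose them modulo each prime power
$\ell^e$ exactly dividing $m$. If $\ell\nmid d_1d_2d_3$, take $(1,1,-2)$. If
$\ell\mid d_i$, let $a_i$ be the $\ell$-part of $d_i$, and let the other two
entries be $1$ and $-1-a_i$.

Let $C/\F_p$ be the smooth projective model of $Y^m=X^{a_1}(1-X)^{a_2}$. It is
geometrically connected, because $\gcd(a_1,a_2,m)=1$. The function $X$ makes
it a tame cover of degree $m$ of the line, unramified outside $0,1,\infty$,
with $d_1,d_2,d_3$ geometric points above these three points. By the
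Riemann--Hurwitz formula, $C$ has genus $g$.

The formulas $X=U^m$, $Y=U^{a_1}V^{a_2}$ show that $C$ is dominated by the
Fermat curve $U^m+V^m=1$, hence by the Hermitian curve $U^{q+1}+V^{q+1}=1$.
The latter has genus $q(q-1)/2$ and $q^3+1$ points over $\F_{q^2}$, so it is
maximal. The Jacobian of $C$ is an isogeny factor of its Jacobian, and
therefore $C$ is maximal too.
\end{proof}

\section{The set of primes attached to a characteristic}
\label{primes}

From now on $p$ is odd. The letter $\ell$ always denotes a prime, and $\chi$
is the non-trivial Dirichlet character modulo $4$. For an odd positive integer
$m$, quadratic reciprocity gives
\begin{equation}
\label{jacobi}
\leg{-p}{m}=\chi(m)^{(p+1)/2}\leg{m}{p}.
\end{equation}

\begin{definition}
We let $\cP_p$ be the set of primes $\ell\nmid 2p$ such that the order of $p$
in $\F_\ell^*$ is congruent to $2$ modulo $4$.
\end{definition}

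\begin{lemma}
\label{order}
\begin{enumerate}
\item If all prime factors of $m>1$ lie in $\cP_p$, then $m$ divides $p^r+1$
for some odd $r$, and $\leg{-p}{m}=1$.
\item If $\ell\equiv 3\pmod 4$ and $\leg{-p}{\ell}=1$, then $\ell\in\cP_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\ell\in\cP_p$, the order of $p$ modulo any power of $\ell$ is twice an
odd number. So the order of $p$ modulo $m$ is $2r$ with $r$ odd, and $p^r$ has
order $2$ in the cyclic group $(\Z/\ell^e\Z)^*$ for every prime power
$\ell^e\mid m$. Thus $p^r\equiv -1\pmod m$. It follows that $-p$ has odd order
modulo $m$, so it is a square.

(2) Here $p$ is a non-square in a cyclic group whose order is twice an odd
number.
\end{proof}

Densities of sets of this kind were computed by Hasse (\cite{Ha}). A lower
bound is enough for us.

\begin{lemma}
\label{density}
The set $\cP_p$ contains a set of primes $\ell\equiv 3\pmod 4$ of natural
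density $1/4$ and a set of primes $\ell\equiv 5\pmod 8$ of natural density
$1/16$.
\end{lemma}

\begin{proof}
The first set is that of Lemma \ref{order}\,(2). If $\ell\equiv 5\pmod 8$,
then $\ell\in\cP_p$ exactly when $p$ is a square but not a fourth power in
$\F_\ell^*$. The field $\Q(\zeta_8,p^{1/4})$ is Galois of degree $16$ over
$\Q$, because $T^4-p$ is an Eisenstein polynomial at the primes of
$\Q(\zeta_8)$ above $p$. The conditions on $\ell$ say that its Frobenius
element is $\zeta_8\mapsto\zeta_8^5$, $p^{1/4}\mapsto -p^{1/4}$. We conclude
by Chebotarev's theorem.
\end{proof}

We shall also let $p$ vary. Write $v_2$ for the $2$-adic valuation.

\begin{lemma}
\label{random}
Let $\cP$ be the random set of odd primes which contains each $\ell$
independently with probability $2^{-v_2(\ell-1)}$. For all finite sets
$A\subseteq B$ of odd primes, the set of primes $p$ with $\cP_p\cap B=A$ has a
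natural density, equal to the probability that $\cP\cap B=A$.
\end{lemma}

\begin{proof}
The proportion of elements of $\F_\ell^*$ of order $2$ modulo $4$ is
$2^{-v_2(\ell-1)}$. Now use the Chinese remainder theorem and the prime number
theorem for arithmetic progressions.
\end{proof}

\section{Main theorems and corollaries}
\label{theorems}

Our first theorem concerns a fixed characteristic.

\begin{theorem}
\label{main}
Let $p$ be an odd prime, and let $g_0$ and $M\geq 1$ be integers. If $p=3$,
assume that $3$ divides $g_0$ and $M$. Then
$$
\liminf_{X\to\infty}\ \frac{M}{X}\,
\#\{g\leq X:\ g\equiv g_0 \ (\mathrm{mod}\ M),\ g\in\cG_p\}\ \geq\ \frac14 .
$$
In particular, the set of genera of supersingular curves over $\F_p$ has lower
density at least $1/4$ if $p\geq 5$, and at least $1/12$ if $p=3$.
\end{theorem}

For the second, recall that $\delta(g)$ is the lower natural density, within
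the set of all primes, of the set of $p$ such that $g\in\cG_p$.

\begin{theorem}
\label{main2}
We have
$$
\lim_{X\to\infty}\ \frac1X\sum_{g\leq X}\delta(g)=1 .
$$
\end{theorem}

The proofs occupy Sections \ref{sieve} to \ref{proof2}. Since
$\delta(g)\leq 1$, Theorem \ref{main2} can be restated as follows.

\begin{corollary}
Let $\varepsilon>0$. For all $g$ outside a set of density zero, the primes $p$
for which there is a supersingular curve of genus $g$ over $\F_p$ have lower
density greater than $1-\varepsilon$.
\end{corollary}

All the curves in the proofs are supplied by Proposition \ref{curve}, which
gives the following.

\begin{corollary}
\label{maximal}
Theorems \ref{main} and \ref{main2} remain true when $\cG_p$ is replaced by
the set of genera of curves over $\F_p$ which are maximal over $\F_{p^{2r}}$
for some $r$.
\end{corollary}

\begin{remark}
The restriction for $p=3$ is inherent in our curves. Every prime in $\cP_3$ is
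$1$ modulo $3$, so a branch datum made of such primes has
$2g-2\equiv 1\pmod 3$. The constant $1/4$, on the other hand, comes from the
level of the sieve. We expect $\cG_p$ to have density $1$ for each $p\geq 5$,
but we do not prove it.
\end{remark}

\section{A sieve weight}
\label{sieve}

Fix real numbers $0<\eta<\theta<1/4$ and $w\geq 3$, and a positive integer $W$
divisible by $4$ and by every prime up to $w$. We let $x\to\infty$. Terms
$o(1)$ may depend on all the fixed parameters, whereas implied constants are
absolute unless a subscript says otherwise. We write $\omega(d)$ for the
number of distinct prime factors of $d$, and $[a,b]$ for the least common
multiple. Mertens' estimates, the Brun--Titchmarsh inequality and the other
standard facts used below can be found in \cite{MoVa}.

We use Selberg's weight, written in terms of Ramanujan sums as in Ramar\'e's
enveloping sieve (\cite{Ra}). Removing the small primes by means of $W$ is the
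device used in \cite{GrTa}.

Let $\cD$ be the set of squarefree positive integers coprime to $W$, and put
$D=x^\theta$. For $\ell\nmid W$, $d\in\cD$ and $k\in\Z$, define
$$
\psi_\ell(k)=\begin{cases}-1&\text{if }\ell\mid k,\\
1/(\ell-1)&\text{if }\ell\nmid k,\end{cases}
\qquad\qquad \psi_d=\prod_{\ell\mid d}\psi_\ell .
$$
The function $\psi_\ell$ has mean zero on $\Z/\ell\Z$ and satisfies
\begin{equation}
\label{square}
\psi_\ell^2=\frac1{\ell-1}-\frac{\ell-2}{\ell-1}\,\psi_\ell .
\end{equation}
Put
$$
S=\sum_{d\in\cD,\ d\leq D}\psi_d,\qquad
G=\sum_{d\in\cD,\ d\leq D}\frac1{\varphi(d)},\qquad \nu=\frac{S^2}{G}.
$$
It is standard that
\begin{equation}
\label{G}
G=(\theta+o(1))\,\frac{\varphi(W)}{W}\,\log x .
\end{equation}

We call a positive integer \emph{rough} if all its prime factors exceed
$x^\eta$. We put $\nu^*(k)=\nu(k)$ if $k$ is rough, and $\nu^*(k)=0$
otherwise.

\begin{lemma}
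\label{weight}
\begin{enumerate}
\item We have $\nu=\sum_{d\in\cD}\gamma_d\psi_d$, where $\gamma_1=1$,
$|\gamma_d|\leq 3^{\omega(d)}$, and $\gamma_d=0$ if $d$ has a prime factor
greater than $D$.
\item Let $k(j)$ and $k'(j)$ be linear polynomials with integer coefficients,
and let $I$ be an interval of length $|I|$. If $\mu_1$ and $\mu_2$ are the
mean values of the periodic functions $\nu(k(j))$ and $\nu(k(j))\nu(k'(j))$,
then
\begin{align*}
\sum_{j\in I}\nu(k(j))&=\mu_1|I|+O(D^2),\\
\sum_{j\in I}\nu(k(j))\nu(k'(j))&=\mu_2|I|+O(D^4).
\end{align*}
\item We have $\nu^*(k)\leq 16^{1/\eta}G$ for $1\leq k\leq x^2$, and
$\nu^*(k)=G$ if $k$ is a prime greater than $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write the terms of $S^2$ as $\psi_{ca}\psi_{cb}=\psi_{ab}\psi_c^2$, with
$a,b,c$ pairwise coprime. By \eqref{square}, $\psi_c^2$ is a sum over the
factorizations $c=c_0c_1$ of terms $\kappa(c_1)\psi_{c_1}/\varphi(c_0)$, where
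$|\kappa(c_1)|\leq 1$ and $\kappa(1)=1$. Such a term contributes to the
coefficient of $\psi_d$ for $d=abc_1$. Given $d$, there are $3^{\omega(d)}$
choices of $(a,b,c_1)$. For each of them the sum of $1/\varphi(c_0)$ is at
most $G$, with equality if $d=1$.

(2) Expanding $\psi_\ell(k)=(1-\ell\,\mathbf 1_{\ell\mid k})/(\ell-1)$ gives
$S(k)=\sum_e\lambda_e\mathbf 1_{e\mid k}$, with
$$
\sum_e|\lambda_e|\leq\sum_{d\leq D}\ \prod_{\ell\mid d}\frac{\ell+1}{\ell-1}
\ll D .
$$
Since $G\geq 1$, the two functions of $j$ are linear combinations of indicator
functions of residue classes, and the absolute values of the coefficients add
up to $O(D^2)$ and $O(D^4)$ respectively. Each class contributes an error
$O(1)$.

(3) We have $|\psi_d(k)|=1/\varphi(d/\gcd(d,k))$, so
$|S(k)|\leq 2^{\omega(k)}G$. A rough $k\leq x^2$ has $\omega(k)\leq 2/\eta$.
If $k$ is a prime greater than $D$, it is rough and $S(k)=G$.
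\end{proof}

The next lemma says that $\nu$ is essentially supported on rough numbers.
Observations of this kind appear in work of Pintz (\cite{Pi}).

\begin{lemma}
\label{first}
Let $I\subset(0,\infty)$ be an interval of length $|I|\geq x^{3/4}$, and let
$a$ be coprime to $W$. Then
$$
\sum_{k\in I,\ k\equiv a\ (\mathrm{mod}\ W)}\nu^*(k)
=\bigl(1+O_{W,\theta}(\eta)+o(1)\bigr)\frac{|I|}{W}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{weight}, the same sum with $\nu$ in place of $\nu^*$ is
$|I|/W+O(D^2)$. An integer $k$ in the sum which is not rough is divisible by
some $\ell\leq x^\eta$ with $\ell\nmid W$. If $\ell\mid k$, the terms
$\psi_d(k)$ and $\psi_{\ell d}(k)$ cancel, so that
$$
S(k)=\sum_{d\in\cD,\ \ell\nmid d,\ D/\ell<d\leq D}\psi_d(k).
$$
On a residue class modulo $W\ell$ these functions $\psi_d$ are orthogonal, and
$\psi_d^2$ has mean $1/\varphi(d)$. Hence the mean of $\nu$ on the class
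defined by $k\equiv a\pmod W$ and $\ell\mid k$ is at most
$$
\frac1G\sum_{D/\ell<d\leq D}\frac1{\varphi(d)}\ll\frac{\log\ell}{G}.
$$
By Lemma \ref{weight}\,(2) and \eqref{G}, the integers which are not rough
contribute
$$
\ll\frac{|I|}{WG}\sum_{\ell\leq x^\eta}\frac{\log\ell}{\ell}+x^\eta D^2
\ll_{W,\theta}\eta\,\frac{|I|}{W}+x^{3\theta}.
$$
As $3\theta<3/4$, the lemma follows.
\end{proof}

\section{The number of branch data of a given genus}
\label{variance}

We keep the notation of Section \ref{sieve}, and put
$$
L=\log\log x,\qquad z=\exp(L^2),\qquad X_i=x^{1/L^i}\quad(1\leq i\leq 5).
$$
In the sequence $\log x,\ z,\ X_5,\ X_4,\ X_3,\ X_2,\ X_1,\ x$, each term
eventually exceeds every fixed power of the preceding one. Note also that
\begin{equation}
\label{range}
\log\log X_5-\log\log z=(1+o(1))L .
\end{equation}

\subsection{Cores and systems}

A \emph{core} is a quadruple $u=(u_0,u_1,u_2,u_3)$ of positive integers such
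that $|u|=u_0u_1u_2u_3$ is squarefree, is at most $X_4$, and has all its prime
factors in $(z,X_5]$. The \emph{mass} of a set of cores is the sum of $1/|u|$
over the set.

\begin{lemma}
\label{cores}
Let $\cU$ be a set of primes in $(z,X_5]$ with
$\sum_{\ell\in\cU}1/\ell\geq 0.31\,L$. The set of cores $u$ such that all
prime factors of $|u|$ lie in $\cU$ has mass at least
$(1+o(1))(\log x)^{1.24}$.

Suppose moreover that the sum of $1/\ell$ over the $\ell\in\cU$ with
$\ell\equiv 3\pmod 4$ tends to infinity. Then the cores with $u_0$ in a given
odd class modulo $4$ carry a proportion $1/2+o(1)$ of this mass.
\end{lemma}

\begin{proof}
Without the condition $|u|\leq X_4$, the sum of $1/|u|$ is
$$
\Pi=\prod_{\ell\in\cU}\Bigl(1+\frac4\ell\Bigr)\geq(1+o(1))(\log x)^{1.24},
$$
and the sum of $(\log|u|)/|u|$ is at most
$\Pi\sum_{\ell\in\cU}4(\log\ell)/\ell\ll\Pi\log X_5$. So the quadruples with
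$|u|>X_4$ contribute $O(\Pi/L)$. Finally, the sum of $\chi(u_0)/|u|$ over all
the quadruples is $\prod_{\ell\in\cU}(1+(3+\chi(\ell))/\ell)$, which is
$o(\Pi)$ under the second hypothesis.
\end{proof}

The cores provide the bulk of the branch data. We add three larger primes,
which will serve to separate these data from one another.

\begin{definition}
\label{system}
Let $n_0$ be an even residue class modulo $W$. A \emph{system} for $n_0$
consists of a set $\cB$ of cores and, for each $u\in\cB$ and $i=1,2,3$, a set
$\cQ_i(u)$ of primes in $(X_i,X_i^2]$, subject to the following conditions.
\begin{itemize}
\item[(a)] The mass of $\cB$ is at least $(\log x)^{6/5}$.
\item[(b)] Each $\cQ_i(u)$ lies in a single residue class modulo $W$, and
$$
\sum_{q\in\cQ_i(u)}\frac1q\geq\frac1{4\varphi(W)}.
$$
\item[(c)] If $u\in\cB$ and $q_i\in\cQ_i(u)$, then $n_0+u_1q_1+u_2q_2+u_3q_3$
is coprime to $W$.
\end{itemize}
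\end{definition}

A \emph{tuple} of the system is an element $t=(u;q_1,q_2,q_3)$ with $u\in\cB$
and $q_i\in\cQ_i(u)$. To it we attach the integers
$$
d_i=u_iq_i,\qquad s_t=d_1+d_2+d_3,\qquad N_t=u_0d_1d_2d_3 .
$$
For large $x$, the integer $N_t$ is squarefree and coprime to $W$. The
integers $N_t$ and $s_t$ and the number of tuples are all $x^{o(1)}$.

Let $\cN$ be the set of integers $n\in(x,2x]$ in the class $n_0$, and let $\E$
denote the average over $n\in\cN$. If $n\in\cN$ and $N_t$ divides $n+s_t$,
then
\begin{equation}
\label{datum}
(n+s_t;\,d_1,d_2,d_3)\ \text{ is a branch datum of genus }n/2+1 .
\end{equation}
In this case we put $k_t(n)=(n+s_t)/N_t$. Define
$$
Z(n)=\sum_{t:\ N_t\mid n+s_t}\nu^*(k_t(n)),\qquad\qquad H=\sum_t\frac1{N_t}.
$$
By (a) and (b) we have $H\gg_W(\log x)^{6/5}$. By \eqref{G}, therefore,
\begin{equation}
\label{GH}
G=o(H).
\end{equation}

For a pair of tuples $t,t'$ we write $N=N_t$, $N'=N_{t'}$ and
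$\Delta=s_t-s_{t'}$, and we mark the data of $t'$ with a dash.

\begin{lemma}
\label{separate}
Let $x$ be large, and let $t,t'$ be tuples.
\begin{enumerate}
\item If $q_i=q_i'$ for all $i$ and $q_1q_2\mid\Delta$, then $d_i=d_i'$ for
all $i$.
\item If $d_i=d_i'$ for all $i$, and $k_t(n)$ and $k_{t'}(n)$ are both defined
and rough for some $n$, then $t=t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The integer $d_2+d_3-d_2'-d_3'$ is divisible by $q_1$ and has absolute
value less than $X_1$, so it is zero. Then $d_3-d_3'$ is divisible by $q_2$
and has absolute value less than $X_2$. Hence $d_3=d_3'$ and $d_2=d_2'$. Now
$\Delta=q_1(u_1-u_1')$ is divisible by $q_2>X_4$, which forces $u_1=u_1'$.

(2) We have $u_0k_t(n)=u_0'k_{t'}(n)$. Comparing the prime factors up to
$x^\eta$ gives $u_0=u_0'$. Moreover $d_i$ determines $u_i$ and $q_i$.
\end{proof}

\subsection{The variance}

\begin{proposition}
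\label{var}
Uniformly over all even classes $n_0$ and all systems for $n_0$,
$$
\E\,(Z-H)^2\leq\bigl(O(w^{-1/2})+O_{W,\theta}(\eta)+o(1)\bigr)H^2 .
$$
\end{proposition}

\begin{proof}
For a fixed tuple $t$, the integers $k_t(n)$ fill a residue class modulo $W$
in an interval of length $x/N_t$, and this class is reduced by (c). Lemma
\ref{first} gives
\begin{equation}
\label{mean}
\E Z=\bigl(1+O_{W,\theta}(\eta)+o(1)\bigr)H .
\end{equation}
It is therefore enough to prove that
\begin{equation}
\label{second}
\E Z^2\leq\bigl(1+O(w^{-1/2})+o(1)\bigr)H^2 .
\end{equation}

Expand $Z^2$ as a sum over pairs $(t,t')$. The conditions $N\mid n+s_t$ and
$N'\mid n+s_{t'}$ are compatible only if $\gcd(N,N')$ divides $\Delta$, and we
consider only such pairs. Call a pair
\begin{itemize}
\item \emph{diagonal} if $d_i=d_i'$ for all $i$;
\item \emph{generic} if $\gcd(NN',\Delta)=1$;
\item \emph{exceptional} otherwise.
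\end{itemize}
By Lemma \ref{separate}\,(2), the only diagonal pairs that contribute are
those with $t=t'$. By Lemma \ref{weight}\,(3), their contribution to $\E Z^2$
is at most $16^{1/\eta}G\,\E Z$. This is $o(H^2)$ by \eqref{GH} and
\eqref{mean}.

\smallskip
\emph{Local factors.} For the other pairs we use $\nu^*\leq\nu$. The relevant
$n$ form one residue class modulo $W[N,N']$, say $n=n_1+W[N,N']j$, and
$k=k_t(n)$ and $k'=k_{t'}(n)$ are linear polynomials in $j$. Let $\mu(t,t')$
be the mean value of $\nu(k)\nu(k')$. There are $x^{o(1)}$ pairs and
$D^4=x^{4\theta}$ with $4\theta<1$. So Lemma \ref{weight}\,(2) bounds the
contribution of these pairs by
\begin{equation}
\label{offdiag}
(1+o(1))\sum_{(t,t')}\frac{\mu(t,t')}{[N,N']}+o(1).
\end{equation}
Let $\alpha_\ell$, $\alpha_\ell'$ and $\beta_\ell$ be the means of
$\psi_\ell(k)$, $\psi_\ell(k')$ and $\psi_\ell(k)\psi_\ell(k')$ over $j$
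modulo $\ell$. By Lemma \ref{weight}\,(1) and the Chinese remainder theorem,
$$
\mu(t,t')\leq\prod_{\ell\leq D,\ \ell\nmid W}F_\ell,\qquad
F_\ell=1+3|\alpha_\ell|+3|\alpha_\ell'|+9|\beta_\ell| .
$$
We always have $F_\ell\leq 16$. If $\ell\nmid NN'$, each of $k$ and $k'$ has
exactly one root modulo $\ell$, and the two roots agree if and only if
$\ell\mid\Delta$. In this case $\alpha_\ell=\alpha_\ell'=0$ and
\begin{equation}
\label{local}
F_\ell=\begin{cases}1+9/(\ell-1)&\text{if }\ell\mid\Delta,\\
1+9/(\ell-1)^2&\text{if }\ell\nmid\Delta.\end{cases}
\end{equation}
We shall also use the trivial estimate, valid for any class $a$ modulo any
$e\geq 1$,
\begin{equation}
\label{trivial}
\sum_{X_i<q\leq X_i^2,\ q\equiv a\ (\mathrm{mod}\ e)}\frac1q
\ \leq\ \frac1{X_i}+\frac{\log X_i}{e}.
\end{equation}

\smallskip
\emph{Generic pairs.} Here $\gcd(N,N')=1$ and $0<|\Delta|\leq x$. Suppose that
$\ell\mid N'$. Then $Nk\equiv\Delta\not\equiv 0\pmod\ell$ for all $j$, while
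$k'$ runs through all classes modulo $\ell$. So $\alpha_\ell=1/(\ell-1)$,
$\alpha_\ell'=\beta_\ell=0$ and $F_\ell=1+3/(\ell-1)$. The same value of
$F_\ell$ is found if $\ell\mid N$. The integer $NN'\Delta$ has $O(\log x)$
prime factors, so those greater than $z$ together contribute a factor
$1+o(1)$. All primes not dividing $W$ exceed $w$, and we obtain
$$
\mu(t,t')\leq\bigl(1+O(1/w)+o(1)\bigr)\,\mathfrak S(\Delta),\qquad
\mathfrak S(\Delta)=\sum_{e\mid\Delta}\frac{9^{\omega(e)}}{\varphi(e)},
$$
where $e$ runs over the elements of $\cD$ with no prime factor greater than
$z$.

We bound the sum of $\mathfrak S(\Delta)/NN'$ over all pairs of tuples. Fix
$t'$, $u$, $q_2$ and $q_3$, let $q_1$ vary in $\cQ_1(u)$, and put
$\sigma=\sum 1/q_1$. Since $u_1$ is coprime to $e$, the condition
$e\mid\Delta$ confines $q_1$ to one class modulo $We$. If $e\leq X_1^{1/3}$,
the Brun--Titchmarsh inequality and (b) give
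$$
\sum_{q_1:\ e\mid\Delta}\frac1{q_1}\ll\frac1{\varphi(W)\varphi(e)}
\ll\frac{\sigma}{\varphi(e)}.
$$
If $e>X_1^{1/3}$, this sum is $O(X_1^{-1/4})$ by \eqref{trivial}. Every $e>1$
exceeds $w$, and the sum of $9^{\omega(e)}/\varphi(e)$ over all $e$ is
$O((\log z)^9)$. Hence
\begin{align*}
\sum_{q_1}\frac{\mathfrak S(\Delta)}{q_1}
&\leq\sigma+O\Bigl(\sigma\sum_{e>w}\frac{9^{\omega(e)}}{\varphi(e)^2}\Bigr)
+O\bigl(X_1^{-1/4}(\log z)^9\bigr)\\
&=\bigl(1+O(w^{-1/2})+o(1)\bigr)\sigma .
\end{align*}
Summing over the remaining variables, we find that the generic pairs
contribute at most $(1+O(w^{-1/2})+o(1))H^2$ to \eqref{offdiag}.

\smallskip
\emph{Exceptional pairs.} By \eqref{local} and the bound $F_\ell\leq 16$,
$$
\mu(t,t')\ll 16^{\omega(|u||u'|)}(\log x)^9 .
$$
Also $[N,N']=[\,|u|,|u'|\,]\prod_i[q_i,q_i']$. We claim that, for fixed $u$
and $u'$,
\begin{equation}
\label{claim}
\sum\ \prod_{i=1}^3\frac1{[q_i,q_i']}\ll\frac{(\log x)^2}{z},
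\end{equation}
where the sum is over the choices of the $q_i$ and $q_i'$ which make the pair
exceptional.

Split the sum according to the set of indices $i$ with $q_i=q_i'$. Each
distinct prime variable then carries the weight $1/q$, and its unrestricted
sum is $O(1)$. Since $\gcd(N,N')\mid\Delta$ and the pair is not diagonal,
Lemma \ref{separate}\,(1) shows that $q_h\neq q_h'$ for some $h$.

Suppose first that $q_i=q_i'$ for some $i$. Then $q_i\mid\Delta$. The
coefficient $u_h$ of $q_h$ in $\Delta$ is coprime to $q_i$. So, once the other
variables are fixed, $q_h$ lies in one class modulo $q_i>z$, and
\eqref{trivial} gives the bound $O((\log x)/z)$.

Suppose next that the six primes are distinct. Some prime $\ell\mid NN'$
divides $\Delta$, and $\ell>z$. If $\ell$ is one of the six variables, any
other of the six is confined to one class modulo $\ell$. Otherwise $\ell$ is
one of the $O(\log x)$ prime factors of $|u||u'|$. It divides at most one of
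$u_1$ and $u_2$, so one of $q_1$ and $q_2$ is confined to one class modulo
$\ell$. Each of these $O(\log x)$ cases contributes $O((\log x)/z)$ by
\eqref{trivial}. This proves \eqref{claim}.

A prime factor of $|u||u'|$ can be placed among the entries of $u$ and $u'$ in
$5^2-1=24$ ways. Thus
$$
\sum_{u,u'}\frac{16^{\omega(|u||u'|)}}{[\,|u|,|u'|\,]}
\leq\prod_{\ell\leq x}\Bigl(1+\frac{384}{\ell}\Bigr)\ll(\log x)^{384}.
$$
So the exceptional pairs contribute $O((\log x)^{395}/z)=o(1)$ to
\eqref{offdiag}. This proves \eqref{second} and the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proof1}

Fix $\theta$, $\eta$, $w$ and $W$ as in Section \ref{sieve}, with $W$
divisible by $4pM$. Let $n_0$ be a class modulo $W$ with
$n_0\equiv 2g_0-2\pmod{2M}$. If $p=3$, our hypothesis gives
$n_0\equiv 1\pmod 3$. We first construct a system for $n_0$.

Let $\cB$ be the set of cores $u$ such that all prime factors of $|u|$ lie in
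$\cP_p$ and
\begin{equation}
\label{mod4}
u_0\equiv 1-n_0\pmod 4 .
\end{equation}
Since $1/4+1/16>0.31$, Lemma \ref{density}, partial summation and
\eqref{range} show that $\cP_p\cap(z,X_5]$ satisfies both hypotheses of Lemma
\ref{cores}. So condition (a) holds for large $x$.

For $u\in\cB$, we claim that there are reduced classes $c_1,c_2,c_3$ modulo
$W$ such that, with $m_0=n_0+u_1c_1+u_2c_2+u_3c_3$,
\begin{equation}
\label{classes}
c_i\equiv 3\ (\mathrm{mod}\ 4),\quad \leg{-p}{c_i}=1,\quad
\gcd(m_0,W)=1,\quad \leg{-p}{m_0}=1 .
\end{equation}
The symbols are evaluated on positive representatives. By the Chinese
remainder theorem we may treat each prime factor of $W$ separately.

At the prime $2$, the first condition makes $m_0$ odd and determines it modulo
$4$. At a prime $\ell\mid W$ other than $2$ and $p$, choose $c_2$ and $c_3$
arbitrarily. At most one of the $\ell-1\geq 2$ choices of $c_1$ modulo $\ell$
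gives $\ell\mid m_0$. At the prime $p$, formula \eqref{jacobi} shows that the
conditions prescribe the Legendre symbols of the $c_i$ and of $m_0$. Each
$u_ic_i$ may then take $(p-1)/2$ values modulo $p$. By the Cauchy--Davenport
theorem, $m_0$ takes at least $\min(p,(3p-7)/2)$ values. For $p\geq 5$ this
exceeds $(p+1)/2$, so one of the values has the prescribed symbol. For $p=3$
we have $u_i\equiv c_i\equiv n_0\equiv 1\pmod 3$, so $m_0\equiv 1\pmod 3$, as
required. This proves the claim.

Let $\cQ_i(u)$ be the set of all primes in $(X_i,X_i^2]$ in the class $c_i$.
The sum of their reciprocals is $(\log 2+o(1))/\varphi(W)$, so (b) holds, and
(c) is part of \eqref{classes}. These primes lie in $\cP_p$ by Lemma
\ref{order}\,(2). Thus all prime factors of every $N_t$ lie in $\cP_p$.

Now suppose that $n\in\cN$ and that $k=k_t(n)$ is defined and \emph{prime} for
some tuple $t$. We show that $k\in\cP_p$. Any three odd integers satisfy
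$d_1+d_2+d_3\equiv d_1d_2d_3+2\pmod 4$. Since $n$ is even, the equation
$ku_0d_1d_2d_3=n+s_t$ gives $ku_0\equiv n-1\pmod 4$. By \eqref{mod4}, it
follows that $k\equiv 3\pmod 4$. By \eqref{classes} and Lemma
\ref{order}\,(1),
$$
\leg{-p}{k}=\leg{-p}{n+s_t}\leg{-p}{N_t}=1 .
$$
So $k\in\cP_p$ by Lemma \ref{order}\,(2). Hence all prime factors of
$n+s_t=kN_t$ lie in $\cP_p$. By \eqref{datum}, Lemma \ref{order}\,(1) and
Proposition \ref{curve}, we conclude that $n/2+1\in\cG_p$.

It remains to count such $n$. Let $r(n)$ be the number of tuples $t$ for which
$k_t(n)$ is defined and prime, and let $\rho$ be the proportion of $n\in\cN$
with $r(n)>0$. For fixed $t$, the integers $k_t(n)$ fill a reduced class
modulo $W$ in the interval $((x+s_t)/N_t,(2x+s_t)/N_t]$. Since $W$ is fixed
and $N_t$, $s_t$ are $x^{o(1)}$, the prime number theorem for arithmetic
progressions shows that $(1+o(1))x/(N_t\varphi(W)\log x)$ of them are prime,
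uniformly in $t$. Together with \eqref{G}, this gives
$$
G\cdot\E r=(\theta+o(1))H .
$$
On the other hand, these primes exceed $D$, so $G\,r(n)\leq Z(n)$ by Lemma
\ref{weight}\,(3). Therefore
$$
G\cdot\E r\leq\E\bigl(Z\,\mathbf 1_{r>0}\bigr)\leq\rho H+\E|Z-H| .
$$
By the Cauchy--Schwarz inequality and Proposition \ref{var},
$$
\rho\geq\theta-O(w^{-1/4})-O_{W,\theta}(\eta^{1/2})-o(1).
$$

This holds for each of the classes $n_0$. The same lower bound thus holds for
the proportion of elements of $\cG_p$ among the $g\equiv g_0\pmod M$ with
$x<2g-2\leq 2x$. That proportion does not depend on the parameters. Let
$x\to\infty$, then $\eta\to 0$, then $w\to\infty$, and finally
$\theta\to 1/4$. Its lower limit is then at least $1/4$, and the theorem
follows by summing over dyadic intervals. \qed

\section{Proof of Theorem \ref{main2}}
\label{proof2}

Let $\cP$ be the random set of Lemma \ref{random}. For an even $n\in(x,2x]$,
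let $P(n)$ be the probability that there is a branch datum $(m;d_1,d_2,d_3)$
of genus $n/2+1$ such that $m\leq 3x$ and all prime factors of $m$ lie in
$\cP$. This event involves only finitely many primes. By Lemmas \ref{random}
and \ref{order}\,(1) and Proposition \ref{curve},
\begin{equation}
\label{transfer}
\delta(n/2+1)\geq P(n).
\end{equation}

Let $\varepsilon>0$ and take $\theta=1/5$. Choose $w$, then $W$, then $\eta$,
so that Proposition \ref{var} gives $\E(Z-H)^2\leq\varepsilon H^2$ for all
large $x$ and all systems. Fix an even class $n_0$ modulo $W$.

We first use the small primes of $\cP$ to build a system. A prime $\ell$ lies
in $\cP$ with probability $1/2$ if $\ell\equiv 3\pmod 4$, and with probability
$1/4$ if $\ell\equiv 5\pmod 8$. By \eqref{range}, the sum of $1/\ell$ over
$\cP\cap(z,X_5]$ has expectation at least $(5/16+o(1))L$. For $i=1,2,3$ and a
reduced class $c$ modulo $W$ with $c\equiv 3\pmod 4$, the sum of $1/q$ over
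the primes $q\in\cP\cap(X_i,X_i^2]$ in the class $c$ has expectation
$(\log 2+o(1))/(2\varphi(W))$. All these sums have variance $o(1)$. Hence,
with probability $1-o(1)$, the first is at least $0.31L$ and all the others
are at least $1/(4\varphi(W))$. This event depends only on the set of primes
of $\cP$ up to $x^\eta$. We condition on a value of that set for which the
event holds.

Let $\cB$ be the set of cores $u$ such that all prime factors of $|u|$ lie in
$\cP$. For $u\in\cB$, choose reduced classes $c_i$ modulo $W$ with
$c_i\equiv 3\pmod 4$ such that $n_0+u_1c_1+u_2c_2+u_3c_3$ is coprime to $W$.
This is possible because each odd prime $\ell\mid W$ excludes at most one
value of $c_1$ modulo $\ell$. Let $\cQ_i(u)$ be the set of primes of
$\cP\cap(X_i,X_i^2]$ in the class $c_i$. By Lemma \ref{cores} this is a system
for $n_0$, and all prime factors of every $N_t$ lie in $\cP$. By Chebyshev's
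inequality, $Z(n)\geq H/2$ for all but a proportion $4\varepsilon$ of the
$n\in\cN$.

Next we discard the large primes which are unlikely to lie in $\cP$. Let
$V\geq 1$ be a fixed integer, and call a rough integer \emph{bad} if it has a
prime factor congruent to $1$ modulo $2^{V+1}$. A bad integer up to $K\leq 3x$
has the form $\ell j$, where $\ell\equiv 1\pmod{2^{V+1}}$ and $j\leq K/x^\eta$
is rough. By the Brun--Titchmarsh inequality and Mertens' estimate, the number
of these is, for large $x$,
$$
\ll\frac{K}{2^V\eta\log x}\sum_{j\leq 3x,\ j\text{ rough}}\frac1j
\ \ll\ \frac{K}{2^V\eta^2\log x}.
$$
Let $Z_{\mathrm{bad}}(n)$ be the part of $Z(n)$ coming from the tuples with
$k_t(n)$ bad. Taking $K=3x/N_t$, and using Lemma \ref{weight}\,(3) and
\eqref{G}, we obtain $\E Z_{\mathrm{bad}}\ll_{W,\eta}2^{-V}H$. Choose $V$,
depending only on $\varepsilon$, $W$ and $\eta$, so that
$\E Z_{\mathrm{bad}}\leq\varepsilon H$. Then $Z_{\mathrm{bad}}(n)\leq H/4$ for
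all but a proportion $4\varepsilon$ of the $n\in\cN$.

Thus $Z(n)-Z_{\mathrm{bad}}(n)\geq H/4$ for a proportion at least
$1-8\varepsilon$ of the $n\in\cN$. Fix such an $n$. By Lemma
\ref{weight}\,(3), there are at least
$$
J=\frac{H}{4\cdot 16^{1/\eta}G}
$$
tuples $t$ for which $k_t(n)$ is defined, rough and not bad. By \eqref{GH},
$J\to\infty$ uniformly.

The integers $k_t(n)$ attached to two distinct such tuples $t,t'$ are coprime.
Indeed, if $\Delta=0$, comparing the prime factors up to $x^\eta$ in
$Nk_t(n)=N'k_{t'}(n)$ gives $N=N'$. Then $q_i=q_i'$ for all $i$, and $t=t'$ by
Lemma \ref{separate}. So $0<|\Delta|<x^\eta$. A common prime factor of
$k_t(n)$ and $k_{t'}(n)$ would divide $\Delta$ and exceed $x^\eta$, which is
impossible.

Each of these integers has at most $2/\eta$ prime factors. The factors exceed
$x^\eta$, so they are unaffected by the conditioning, and each lies in $\cP$
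with probability at least $2^{-V}$. The events that all prime factors of
$k_t(n)$ lie in $\cP$ are therefore independent, and each has probability at
least $2^{-2V/\eta}$. At least one of them occurs with probability at least
$$
1-\bigl(1-2^{-2V/\eta}\bigr)^{J}=1-o(1).
$$
When one occurs, \eqref{datum} is a branch datum of the kind required in the
definition of $P(n)$.

Averaging over $n\in\cN$ and removing the conditioning, we get
$\E P\geq 1-8\varepsilon-o(1)$. This holds for every even class $n_0$, and
$\varepsilon$ is arbitrary. By \eqref{transfer}, the average of $\delta(g)$
over the $g$ with $x<2g-2\leq 2x$ tends to $1$. The theorem follows by summing
over dyadic intervals. \qed

\end{document}
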